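\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\trace}{trace}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ss}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\lf}{\mathfrak l}
\newcommand{\cc}{\mathfrak c}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{pred}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}

\title[Totally geodesic Riemannian foliations]{Totally geodesic Riemannian foliations of symmetric spaces}
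\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Riemannian foliations with totally geodesic leaves on Riemannian symmetric spaces of arbitrary rank, and on their connected open subsets. The proof starts from curvature identities for Killing vector fields of constant length. We show that on an irreducible space other than a sphere the transvections of every leaf preserve the foliation, and that the isometries preserving it act transitively. Reducible spaces are treated by means of Clifford-Killing spaces.

\vspace{2mm}\noindent Key words and phrases: symmetric space, Riemannian foliation, Riemannian submersion, totally geodesic submanifold, Killing field of constant length, Clifford-Killing space.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and the main result}

In this paper we find all foliations named in the title. A foliation is \emph{Riemannian} if locally its leaves are the fibers of a Riemannian submersion. If the leaves are also totally geodesic, we speak of a \emph{TGR-foliation}. The Clifford parallels on $S^3$ form the oldest example.

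Such foliations of rank one symmetric spaces were classified by Escobales and Ranjan \cite{E1,E2,E3,R1}. In 1986 Ranjan asked whether on compact simple Lie groups one gets only cosets \cite{R2}, and Speran\c{c}a answered this affirmatively \cite{Sp}. Murphy and Nagy treated complex foliations of Hermitian symmetric spaces \cite{MN}. As far as we know, the problem has remained open for general symmetric spaces. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a simply connected irreducible symmetric space, and let $\F$ be a foliation of a connected open subset of $M$ with $0<\dim\F<\dim M$. Then $\F$ is a TGR-foliation if and only if, up to an isometry of $M$, it is the restriction of one of the following:

1) a Hopf fibration $S^{2n+1}\to\C P^n$, $S^{4n+3}\to\mathbb HP^n$ or $S^{15}\to S^8$;

2) a twistor fibration $\C P^{2n+1}\to\mathbb HP^n$, $n\ge1$, or $SO(2n)/U(n)\to S^{2n-2}$, $n\ge4$;

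3) one of three foliations of $SU(2n)/Sp(n)$, $n\ge3$: by the orbits of a Killing field of constant length, or by the fibers of the projection onto $S^{4n-3}$ or onto $\C P^{2n-2}$ (see Example \ref{exQ});

4) the foliation of a compact simple Lie group by the left cosets of a connected Lie subgroup.
\end{theorem}

\begin{theorem}\label{main2}
The TGR-foliations of connected open subsets of simply connected symmetric spaces are, up to isometry, exactly the restrictions of direct products of the following foliations: those with a single leaf; the fibration $S^{15}\to S^8$; the twistor fibrations; the octonionic foliation of $S^7\times S^7$ (Example \ref{exO}); and foliations of Clifford-Killing type (Example \ref{exCK}).
\end{theorem}

The starting idea comes from the classification of Clifford-Wolf homogeneous manifolds by Berestovski\u\i{} and Nikonorov \cite{BN}. For a Killing field $\xi$ of constant length, the skew-symmetric operator $\nabla\xi$ is a square root of $-R(\cdot,\xi)\xi$, and this forces the latter operator to be parallel along $\xi$ \cite[Proposition 1, Theorem 5]{BN}. In \cite{BN} this serves to show that a space is symmetric. Here the space is symmetric from the outset. A TGR-foliation supplies such a square root $A_\xi$ for every vector $\xi$ tangent to a leaf, and we exploit its linear dependence on $\xi$.

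The first section contains definitions and examples. In the second we derive the basic identities and show that local foliations extend to global ones.

In Section 3 we compute the tensor $A$ along a geodesic of a leaf. This leads in Section 4 to the central Theorem \ref{par}: on an irreducible space other than a sphere, $A$ is parallel along the leaves.

In Section 5 we deduce that the foliation is invariant under a transitive group of isometries. In Section 6, Onishchik's list of such groups gives Theorem \ref{main}. The last section is devoted to Theorem \ref{main2}.

\section{Preliminaries}

All objects are $C^\infty$-smooth, and $M$ is a simply connected symmetric space. We put $R(v,w)=[\nabla_v,\nabla_w]-\nabla_{[v,w]}$ and $R_v=R(\cdot,v)v$. If $M$ is of compact type and a point $x$ is fixed, then $\g=\kk\oplus\p$ is the Cartan decomposition of the isometry algebra, with involution $\sigma$ and $\p=T_xM$. Thus $R(u,v)w=-[[u,v],w]$. We extend the metric of $\p$ to an invariant inner product on $\g$ with $\kk\perp\p$, and bilinearly to $\g^\C$. For these and other standard facts see \cite{Hel}.

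For a foliation $\F$, let $\V$ and $\Hh$ be its tangent (vertical) and normal (horizontal) bundles, and let $P$ be the orthogonal projection onto $\V$. As a rule, $U,V,W,\xi,\eta$ are vertical and $X,Y,Z$ are horizontal. Put
$$A_UX=(\nabla_XU)^{\Hh}.$$
The foliation is Riemannian exactly when all the operators $A_U$ are skew-symmetric. A horizontal field $X$ is \emph{basic} if $[X,U]$ is vertical for all $U$.

\begin{lemma}\label{crit}
$\F$ is a TGR-foliation if and only if $P$ is a Killing tensor, that is, $\la Pv,v\ra$ is a first integral of the geodesic flow.
\end{lemma}

\begin{proof}
For $v=U+X$ we have $\la(\nabla_vP)v,v\ra=2\la\nabla_UU,X\ra+2\la A_UX,X\ra$, and the two terms have different degrees in $X$.
\end{proof}

\begin{definition}[\cite{BN}]
A Clifford-Killing space is a vector space of Killing fields of constant length.
\end{definition}

If such a space is closed under the bracket, we call it a \emph{CK-algebra}. Its orbits form a TGR-foliation, since $\la Pv,v\ra=\sum\la K_a,v\ra^2$ for an orthonormal basis $K_a$. This accounts for the cosets and for the Hopf fibrations with fibers $S^1$ and $S^3$. Killing fields of constant length on symmetric spaces are well understood \cite{Wolf,BN}.

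The next two examples are known; compare \cite{KS}. In both we use the following remark. Let $\pi:M\to B$ be equivariant and onto, for a transitive isometry group $G'$ of $M$. Suppose that every $G'_x$-invariant inner product on $T_{\pi(x)}B$ is $G'_{\pi(x)}$-invariant. Then $\pi$ is a Riemannian submersion for a suitable metric on $B$.

\begin{example}\label{exT}
View $SO(2n)/U(n)$ as a space of orthogonal complex structures $j$ on $\R^{2n}$, and fix a unit vector $e$. The remark applies to the map $j\mapsto je\in S^{2n-2}$ with $G'=SO(2n-1)$. The fibers $SO(2n-2)/U(n-1)$ are totally geodesic. The same holds for $\C P^{2n+1}\to\mathbb HP^n$ with $G'=Sp(n+1)$. These are the twistor fibrations.
\end{example}

\begin{example}\label{exQ}
View $Q_n=SU(2n)/Sp(n)$, $n\ge3$, as an orbit of quaternionic structures $j$ on $\C^{2n}$. The stabilizer $G'=SU(2n-1)$ of the first basis vector $e$ is transitive on $Q_n$. It commutes with the Killing field $\Theta=i\diag(2n-1,-1,\dots,-1)$, which therefore has constant length. Let $\G_1$ be the foliation by the orbits of $\Theta$. Let $\G_2$ and $\G_3$ consist of the fibers of $j\mapsto je\in S^{4n-3}$ and of $j\mapsto\C je\in\C P^{2n-2}$. The remark applies to both maps. Their fibers are the totally geodesic submanifolds $Q_{n-1}$ and $\exp(\R\Theta)Q_{n-1}$. Note that $\Theta$ preserves $\G_2$ and is orthogonal to its leaves.
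\end{example}

\begin{example}\label{exO}
Identify each of two round $7$-spheres, of any radii, with the unit octonions. The octonionic foliation of $S^7\times S^7$ consists of the fibers of $(x,y)\mapsto yx^{-1}$. This map is a homothety in each variable separately, so it is a Riemannian submersion up to scale. Its fibers $\{(x,ax)\}$ are totally geodesic.
\end{example}

\begin{example}\label{exCK}
Let $M=M'\times Q_{n_1}\times\dots\times Q_{n_s}$, $s\ge0$. Let $\cc$ be a CK-algebra on $M$, possibly zero, whose fields have constant multiples of $\Theta$ as their components on each $Q_{n_i}$. Then $\cc$ and the foliations $\G_2$ of the last $s$ factors span an integrable distribution. By Lemma \ref{crit} it defines a TGR-foliation. We say that it is of Clifford-Killing type.
\end{example}

\section{Some structure results}

From now on $\F$ is a TGR-foliation. Let $D$ denote the connections induced on $\V$ and $\Hh$. The following formulas are due to O'Neill \cite{ON}; see also \cite{GW}.

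\begin{lemma}\label{oneill}
If $X$ is basic, then $\nabla_UX=A_UX$. For all vertical $U,W$ and horizontal $X,Y,Z$,
\begin{gather}
(D_WA)_UX+A_UA_WX=R(W,X)U,\label{vert}\\
\la(D_XA)_UY,Z\ra=\la R(X,U)Y,Z\ra.\label{hor}
\end{gather}
\end{lemma}

\begin{proof}
For basic $X$, the field $\nabla_UX$ is horizontal and $[U,X]$ is vertical. This gives the first assertion. The vector $R(W,X)U$ is horizontal, since $R(\V,\V)\V\subset\V$. Its expansion for basic $X$ is (\ref{vert}). Similarly, $(R(X,Y)U)^\Hh=(D_XA)_UY-(D_YA)_UX$. So the difference of the two sides of (\ref{hor}) is symmetric in $X,Y$ and skew-symmetric in $Y,Z$. Hence it is zero.
\end{proof}

The analogue of the identities of \cite{BN} follows at once.

\begin{pred}\label{key}
For vertical $\xi$ we have $A_\xi^2=-R_\xi|_\Hh$ and $(D_\xi A)_\xi=0$.
\end{pred}

\begin{proof}
Put $U=W=\xi$ in (\ref{vert}) and separate the symmetric and skew-symmetric parts.
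\end{proof}

Define a vertical vector $\Phi(Y,Z)$ by $\la\Phi(Y,Z),U\ra=\la A_UY,Z\ra$. Put
$$S_\xi(X,Y,Z)=\la R(X,\xi)Y,Z\ra.$$

\begin{pred}\label{kill}
For basic $Y,Z$, the field $\Phi(Y,Z)$ is Killing on every leaf. The operator $A_\xi$, acting as a derivation, annihilates the trilinear form $S_\xi$ on $\Hh$.
\end{pred}

\begin{proof}
By Proposition \ref{key} and Lemma \ref{oneill}, $\la A_\xi Y,Z\ra$ is constant along a vertical geodesic with velocity $\xi$. This is the first assertion.

The flow of a basic field $X$ maps leaves isometrically to leaves. So $[X,\Phi(Y,Z)]=D_X(\Phi(Y,Z))$ is Killing on the leaves. Since $D_XY$ and $D_XZ$ are basic, the same is true of $(D_X\Phi)(Y,Z)$. By (\ref{hor}), $S_\xi(X,Y,Z)$ is constant along our geodesic. Differentiate it, using $\nabla R=0$ and Lemma \ref{oneill}.
\end{proof}

\begin{pred}\label{ext}
A TGR-foliation of a connected open subset of $M$ is real analytic, is determined by the values of $P$ and $A$ at one point, and extends to a TGR-foliation of $M$.
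\end{pred}

\begin{proof}
Extend $A$ by zero to a tensor on $TM$. Then $\nabla P$ is determined by $(\nabla_vP)U=A_Uv$. Together with (\ref{vert}) and (\ref{hor}), this expresses $\nabla(P,A)$ as a universal polynomial in $P,A,R$. Along the geodesics issuing from a point $x$, in parallel frames, we obtain an ordinary differential equation with analytic parameters. This proves the first two assertions.

The solution is analytic on its maximal star-shaped domain in the ball $B(x,\delta)$, where $\delta$ is the injectivity radius of $M$. By analyticity, it defines a TGR-foliation on that domain. Then $P$ and $A$ are bounded, by Proposition \ref{key}, so the domain is the whole ball. Since $\delta$ does not depend on $x$, the foliation can be continued along every path. It remains to recall that $M$ is simply connected.
\end{proof}

Henceforth $\F$ is defined on all of $M$.

\section{On the tensor $A$ along a geodesic of a leaf}

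Fix $\xi\in\V_x$ and put $J=A_\xi$. Write $\Hh_x^\C=\bigoplus_{\beta\in\R}\Hh_\beta$, where $J=i\beta$ on $\Hh_\beta$. For Lie groups, decompositions of this kind were used in \cite{R2,Sp}. For an operator $B$, let $B_{\beta,\gamma}$ be its block from $\Hh_\gamma$ to $\Hh_\beta$.

We identify the tangent spaces along the geodesic $\exp(t\xi)$ by parallel transport. Then $R$, $\V$ and $J$ are constant, and basic fields have the form $e^{tJ}X$. For $W\in\V_x$ we obtain a family of operators $A_W(t)$.

\begin{lemma}\label{ab}
Let $R_\xi W=r^2W$, $r\ge0$. Then $A_W(t)=a_W+e^{tJ}b_W$, where $a_W,b_W$ are constant real operators with the following properties:

1) $a_W\Hh_\gamma\subset\Hh_{\gamma+r}+\Hh_{\gamma-r}$ for all $\gamma$;

2) $b_W$ maps $\Hh_{\pm r}$ to $\Hh_{\mp r}$ and vanishes on the other $\Hh_\gamma$; if $r=0$, then $b_W=0$.

\noindent In particular, $(D_\xi A)_W=Jb_W$ at $x$.
\end{lemma}

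\begin{proof}
Put $B(t)=A_W(t)$. By Proposition \ref{key}, $B'=(D_\xi A)_W=-(D_WA)_\xi$. So (\ref{vert}) shows that $B'+BJ$ and $-B'+JB$ are constant. Hence $B''=JB'=-B'J$. It follows that $B=a+e^{tJ}b+tc$, where $b$ anticommutes with $J$ and vanishes on $\Hh_0$. Since $\trace B^2=-\trace R_W|_\Hh$ is constant, $c=0$.

The Killing field $\Phi(Y,Z)$ is a Jacobi field along our geodesic. Its inner product with $W$ is $\la C(t)Y,Z\ra$, where $C=e^{-tJ}Be^{tJ}$. Thus $C''=-r^2C$. Now
$$C_{\beta,\gamma}=e^{i(\gamma-\beta)t}a_{\beta,\gamma}+e^{i\gamma t}b_{\beta,\gamma},$$
and $b_{\beta,\gamma}=0$ unless $\beta=-\gamma\ne0$. In that case the two exponents differ. So every nonzero term has frequency $\pm r$.
\end{proof}

In the rest of this section $M$ is of compact type. We extend $a_W$ and $b_W$ linearly to all $W\in\V_x$.

\begin{lemma}\label{prod}
Let $R_\xi W=r^2W$ and $R_\xi U=s^2U$ with $r,s>0$, and put $V=R(W,U)\xi$. Then $b_V=0$. If $V=0$ and $r=s=1$, then also $(a_Wb_U)_{\pm2,\mp1}=0$.
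\end{lemma}

\begin{proof}
Let $\Phi=\Phi(Y,Z)$ with $Y,Z$ basic, and let $T$ be the constant operator $R(W,\cdot)U$. By Lemma \ref{oneill},
$$\la\nabla_W\Phi,U\ra=\la G(t)Y,Z\ra,\qquad G(t)=e^{-tJ}\bigl(T-A_W(t)A_U(t)\bigr)e^{tJ}.$$
As $\Phi$ is Killing on the leaf, the derivative of the left side equals $\la R(\xi,\Phi)W,U\ra=\la\Phi,V\ra$. Therefore
\begin{equation}\label{G}
G'(t)=e^{-tJ}A_V(t)e^{tJ}.
\end{equation}
Let $\beta\ne0$. The operators $a_W,a_U$ have no diagonal blocks, so $(A_W(t)A_U(t))_{\beta,-\beta}=(a_Wa_U)_{\beta,-\beta}$. Thus $G'_{\beta,-\beta}$ is a multiple of $e^{-2i\beta t}$. The same block of the right side of (\ref{G}) is $e^{-2i\beta t}(a_V)_{\beta,-\beta}+e^{-i\beta t}(b_V)_{\beta,-\beta}$. Hence $b_V=0$.

If $V=0$ and $r=s=1$, then $G_{2,-1}=e^{-3it}T_{2,-1}-e^{-2it}(a_Wb_U)_{2,-1}$ is constant, so both terms vanish. The other block is the complex conjugate.
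\end{proof}

\begin{pred}\label{sph}
Suppose that $(D_WA)_U\ne0$ for some $W,U\in\V_x$. Then there is an orthogonal splitting $\V_x=\Ss\oplus\Ss'$ with $[\Ss,\Ss']=0$, where $\Ss$ is tangent to a local factor of the leaf of constant positive curvature, and $(D_\xi A)_\eta\ne0$ for some $\xi,\eta\in\Ss$.
\end{pred}

\begin{proof}
Choose a generic $\xi\in\V_x$ with $D_\xi A\ne0$. Then $\mathfrak a=\ker R_\xi|_{\V_x}$ is maximal abelian in $\V_x$. The other eigenspaces of $R_\xi|_{\V_x}$ are the root spaces $\V_\rho$ of the leaf, where $\rho$ runs over its positive roots.

By Lemma \ref{ab}, the kernel of $W\mapsto b_W$ is the sum of $\mathfrak a$ and of subspaces of the $\V_\rho$. It is not all of $\V_x$, so some nonzero $V\in\V_\rho$ is orthogonal to it. Put $k=[\xi,V]\neq0$. By Lemma \ref{prod},
$$\la[k,W],U\ra=-\la R(W,U)\xi,V\ra=0\quad\text{for } W,U\perp\mathfrak a.$$
Also $[k,\mathfrak a]\subset\R V$. Hence $[k,W]=0$ for $W\in\V_{\rho'}$, $\rho'\ne\rho$.

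Write $k=k_++k_-$ and $W=W_++W_-$ as sums of complex weight vectors of $\mathfrak a$. The four brackets $[k_\pm,W_\pm]$ have distinct weights, so all of them vanish. Thus $[k_+,k_-]$ commutes with $W$. But $[k_+,k_-]$ is a nonzero multiple of the vector of $\mathfrak a$ dual to $\rho$. So $\rho$ is orthogonal to every other positive root.

Consequently $\{\pm\rho\}$ is an irreducible component of the root system, and it corresponds to a factor $\Ss$ of constant curvature. The $\Ss'$-component $\xi'$ of $\xi$ commutes with $V$, so $(D_{\xi'}A)_V=0$ by Lemma \ref{ab}. Therefore $(D_{\xi-\xi'}A)_V\ne0$.
\end{proof}

\section{Parallelism of the tensor $A$ along the leaves}

The next theorem is the main step of the paper. It fails for the Hopf fibrations with fibers $S^3$ and $S^7$.

\begin{theorem}\label{par}
Let $M$ be irreducible, compact, and not of constant curvature. Then $(D_WA)_U=0$ for all vertical $W,U$.
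\end{theorem}

\begin{proof}
Assume the contrary. Take $\Ss,\Ss'$ from Proposition \ref{sph}, and scale the metric so that $\Ss$ has curvature $1$. Choose orthonormal $\xi,\eta\in\Ss$ with $N=(D_\xi A)_\eta\ne0$, and let $\Pi$ be their span. By Proposition \ref{key}, $N$ does not change when this basis of $\Pi$ is rotated. Write $\Hh_x=E\oplus E'$, where $E$ is the image and $E'$ the kernel of the skew-symmetric operator $N$.

\emph{Step 1: two curvature identities.}
Let $\zeta\in\Pi$ be a unit vector. By Lemma \ref{ab}, $A_\zeta$ anticommutes with $N$, preserves $E$ and $E'$, and satisfies $A_\zeta^2=-1$ on $E$. So $A_\xi$ and $A_\eta$ anticommute on $E$. The operator $a_\eta=A_\eta-b_\eta$ preserves $E\subset\Hh_1+\Hh_{-1}$ and shifts weights by $\pm1$. Hence it vanishes on $E$, and
\begin{equation}\label{N}
N=A_\xi A_\eta=-A_\eta A_\xi\quad\text{on }E.
\end{equation}
On $E'$ we have $A_\eta=a_\eta$, so $[A_\xi,[A_\xi,A_\eta]]=-A_\eta$ there. The same holds with $\xi$ and $\eta$ interchanged.

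Put $h=R(\xi,\eta)$, so that $h\xi=-\eta$ and $h\eta=\xi$. By (\ref{vert}) and the Bianchi identity, $h=2N-[A_\xi,A_\eta]$ on $\Hh_x$. Thus $h=0$ on $E$, and $[h,A_\zeta]=A_{h\zeta}$ on $E'$. The isotropy element $\varepsilon=e^{\pi h}$ is $-1$ on $\Pi$, so it sends $S_\zeta$ to $-S_\zeta$. By Proposition \ref{kill}, $S_\zeta$ is annihilated by both $A_\zeta$ and $\varepsilon A_\zeta\varepsilon^{-1}$. These operators agree on $E$ and are opposite on $E'$. So $S_\zeta$ is annihilated separately by $A_\zeta|_E\oplus0$ and by $0\oplus A_\zeta|_{E'}$. Since $A_\zeta E=E$, we obtain
\begin{equation}\label{van}
S_\zeta(E,E',E')=0,\qquad S_\zeta(E,E,A_\zeta E')=0.
\end{equation}

Let $\p(\beta)=\ker(R_\xi-\beta^2)$ for $\beta\ge0$. Then
\begin{gather*}
\p(0)=\R\xi\oplus\Ss'\oplus(\p(0)\cap E'),\qquad
\p(1)=(\Ss\cap\xi^\perp)\oplus E\oplus(\p(1)\cap E'),\\
\p(\beta)\subset A_\xi E'\quad\text{for }\beta\ne0,1.
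\end{gather*}

\emph{Step 2: the space $\mathfrak m=\{k\in\kk:[k,\p(0)]=0\}$ has dimension at least $2$.}
Let $X\in E$. By (\ref{vert}) and (\ref{N}), $R(\eta,X)\xi=-NX+A_\xi A_\eta X=0$. So $R(\eta,X)$ preserves $\p(0)$.

For $V\in\Ss'$, Lemma \ref{ab} gives $(D_\eta A)_V=0$ and $[A_V,A_\xi]=0$. Hence $R(\eta,X)V=A_VA_\eta X$ lies in $\p(1)$ as well as in $\p(0)$, and it is zero. Being skew-symmetric, $R(\eta,X)$ now preserves $\p(0)\cap E'$. It vanishes there by (\ref{van}). Thus $[\eta,E]\subset\mathfrak m$. Finally, $\ad_\eta^2=-1$ on $E$, and $\dim E\ge2$.

\emph{Step 3: the eigenvalues of $\ad_\xi$ are $0,\pm i$.}
Write $\g^\C=\bigoplus\g_\beta$, where $\ad_\xi=i\beta$ on $\g_\beta$. Since $\Pi$ generates a copy of $su(2)$, all $\beta$ lie in $\frac12\mathbb Z$. For $\beta>0$, a vector $v\in\p(\beta)^\C$ is a sum $v_++v_-$ with $v_\pm\in\g_{\pm\beta}$ and $v_-=-\sigma v_+$. Both maps $v\mapsto v_\pm$ are bijective.

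Let $0\neq X\in E$, $v\in\p(\beta)$ and $w\in\p(\beta+1)$, where $\beta>0$. Comparing weights and applying $\sigma$, we find
$$\la R(X,\xi)v,w\ra=2i\la[X_+,v_+],w_-\ra.$$
For horizontal $v$ the left side vanishes by (\ref{van}). For vertical $v$ we have $\beta=1$, and
$$R(\xi,X)v=Jb_vX+b_vJX+a_vJX.$$
The first two terms lie in $\p(1)$. Since $JX\in E=b_\eta\Hh_x$ and $R(v,\eta)\xi=0$, the third term is orthogonal to $\p(2)$ by Lemma \ref{prod}. So the left side vanishes again.

Thus $X_+$ commutes with $\mathfrak n=\bigoplus_{\beta>0}\g_\beta$. The elements of $\g_1$ with this property form a nonzero module over the parabolic subalgebra $\g_0+\mathfrak n$. It contains the highest root vector of a simple ideal of $\g^\C$. Since $\sigma$ permutes the simple ideals transitively, we get $|\beta|\le1$ for all weights.

Suppose that $\mathfrak o=\g_{1/2}+\g_{-1/2}\ne0$. Then $\mathfrak o+[\mathfrak o,\mathfrak o]$ is a $\sigma$-invariant ideal, so it equals $\g^\C$. Hence $\g_{-1}=[\g_{-1/2},\g_{-1/2}]$. But for $v,w\in\p(1/2)$, (\ref{van}) gives
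$$0=S_\xi(X,v,w)=2i\la X_+,[v_-,w_-]\ra.$$
This forces $X_+=0$, a contradiction.

\emph{Step 4: conclusion.}
By Step 3, in each simple ideal of $\g$ exactly one simple root is nonzero on $\xi$, and it has coefficient $1$ in the highest root. In particular, the centralizer of $\xi$ in that ideal has one-dimensional center.

If $M$ is a group, then $\g=\h\oplus\h$ and $\xi=(u,-u)$. Here $\mathfrak m$ is isomorphic to the center of the centralizer of $u$ in $\h$. This contradicts Step 2.

Otherwise $\g$ is simple, and the centralizer of $\xi$ is $\R\xi\oplus\mathfrak z$ with $\mathfrak z$ semisimple. The space $\mathfrak m$ is a nonzero $\varepsilon$-invariant ideal of $\mathfrak z$. Outside type $A$, a simple root with coefficient $1$ is an end of the Dynkin diagram, so $\mathfrak z$ is simple. In type $A$, the matrix $\xi$ has two eigenspaces. They are interchanged by $\varepsilon$, since $\varepsilon$ is inner and $\varepsilon\xi=-\xi$. So $\varepsilon$ interchanges the two simple ideals of $\mathfrak z$.

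In both cases $\mathfrak z=\mathfrak m\subset\kk$. Hence $\p(0)=\R\xi$ and $R_\xi=1$ on $\xi^\perp$. Then $M$ has rank one and constant curvature, contrary to the assumption.
\end{proof}

\section{Killing fields preserving the foliation}

In this section $M$ is as in Theorem \ref{par} and $0<\dim\F<\dim M$. Let $\lf\subset\g$ be the Lie algebra of the group of isometries preserving $\F$.

\begin{pred}\label{lie}
At every point $x$ we have $\V_x\subset\lf\cap\p$. For $U\in\V_x$ and $X\in\Hh_x$,
\begin{equation}\label{pm}
A_UX-[U,X]\in\lf,\qquad A_UX+[U,X]\in\lf^\perp.
\end{equation}
\end{pred}

\begin{proof}
The transvections along a vertical geodesic induce parallel transport along it. By Theorem \ref{par} they preserve $P$ and $A$ along this geodesic. So they preserve $\F$, by Proposition \ref{ext}. Thus $\V_x\subset\lf$.

Extend $U$ to a $D$-parallel vertical field along the geodesic $\exp(tX)$. Let $u(t)\in\p$ be its Levi-Civita parallel transport back to $x$. Then $\Ad(\exp tX)u(t)\in\lf$, and the derivative at $t=0$ is $[X,U]+A_UX$.

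Finally, let $v+k\in\lf$ with $v\in\p$, $k\in\kk$. The bracket of this Killing field with a vertical field is vertical. At $x$ this means that $A_Uv^\Hh=[k,U]^\Hh$. Taking the inner product with $X$, we get $\la v+k,A_UX+[U,X]\ra=0$.
\end{proof}

The next result may be compared with the theorem of Ozols \cite{Oz} that a Clifford-Wolf translation of a symmetric space has a transitive centralizer.

\begin{theorem}\label{trans}
The isometries preserving $\F$ act transitively on $M$, that is, $\g=\lf+\kk$.
\end{theorem}

\begin{proof}
Let $\mathcal M\subset\Hh_x$ be the span of all $A_UX$, and let $\mathcal N$ be its orthogonal complement in $\Hh_x$. By Proposition \ref{key}, $\mathcal N=\{Z\in\Hh_x:[Z,\V_x]=0\}$.

Let $Z\in\p\cap\lf^\perp$. By Proposition \ref{lie}, $Z\in\mathcal N$. Fix $U$ and put $TX=[Z,[U,X]]=R(U,X)Z$. The operator $T$ preserves $\Hh_x$, because $[Z,\V_x]=0$. It commutes with $A_U$ by Proposition \ref{kill}, because $A_UZ=0$. For $X\in\Hh_x$ consider
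$$K=A_U^2X-[U,A_UX]=[U,[U,X]]-[U,A_UX]\in\lf.$$
Then $[Z,K]=[U,TX]-A_UTX\in\lf$ by (\ref{pm}). On the other hand, $[Z,K]\in[\lf^\perp,\lf]\subset\lf^\perp$. So $[Z,K]=0$, and its $\kk$-component $[Z,A_U^2X]$ vanishes. Since $A_U^2$ and $A_U$ have the same image, $Z$ belongs to
$$\mathcal C=\{Z\in\mathcal N:[Z,\mathcal M]=0\}.$$

It remains to show that $\mathcal C=0$. Let $Z\in\mathcal C$, and let $Y\in\mathcal N$ be orthogonal to $\mathcal C$. The element $k=[Z,Y]$ commutes with $\V_x$, so it preserves $\mathcal N$, $\mathcal M$ and $\mathcal C$. Hence $|k|^2=\la[k,Z],Y\ra=0$. Thus $\mathcal C$ commutes with its whole orthogonal complement in $\p$, and so it is invariant under $\kk=[\p,\p]$. As $M$ is irreducible and $\mathcal C\ne\p$, we get $\mathcal C=0$.
\end{proof}

\section{The proof of the main result}

We use two known classifications.

\begin{theorem}[\cite{E1,R1}]\label{ER}
A nontrivial Riemannian submersion of a round sphere with connected totally geodesic fibers is congruent to a Hopf fibration.
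\end{theorem}

\begin{theorem}[Onishchik \cite{On}]\label{Oni}
Let a compact simple Lie algebra $\g$ be the sum of two proper subalgebras. Up to order, conjugation of each summand, and an automorphism of $\g$, they occur as $\g',\g''$ in the following table.
$$
\begin{array}{l|l|l}
\g&\g'&\g''\\ \hline
su(2n),\ n\ge2&sp(n)&su(2n-1),\ su(2n-1)\oplus\R\\
so(7)&g_2&so(6),\ so(5),\ so(5)\oplus so(2)\\
so(2n),\ n\ge4&so(2n-1)&su(n),\ u(n)\\
so(4n),\ n\ge2&so(4n-1)&sp(n),\ sp(n)\oplus\R,\ sp(n)\oplus sp(1)\\
so(8)&so(7)&spin(7)\\
so(16)&so(15)&spin(9)
\end{array}
$$
\end{theorem}

The first of the next two propositions recovers the answer to Ranjan's question \cite{Sp}.

\begin{pred}\label{group}
Let $M=H\ne SU(2)$ be a compact simple Lie group, and let $0<\dim\F<\dim M$. Then $\F$ consists of the left or of the right cosets of a connected Lie subgroup.
\end{pred}

\begin{proof}
Here $\g=\h\oplus\h$ and $\kk$ is the diagonal. If $\lf$ contains one of the two summands, then $\F$ is left or right invariant, and we are done. Suppose it contains neither. Let $\lf_1,\lf_2\subset\h$ be the projections of $\lf$. By Theorem \ref{trans}, $\lf_1+\lf_2=\h$ and $\dim\lf\ge\dim\h$.

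If $\lf_1=\h$, then the ideal $\lf\cap(\h\oplus0)$ of $\lf_1$ is zero. So $\lf$ is the graph of an automorphism, and $\lf\cap\kk=0$ by dimension. This is impossible, since every automorphism of $\h$ has a nonzero fixed vector. Hence $\lf_1$, and likewise $\lf_2$, is proper. By Theorem \ref{Oni}, one of them, say $\lf_1$, is simple. Its ideal $\lf\cap(\h\oplus0)$ is nonzero, as $\dim\lf>\dim\lf_2$. Therefore $\lf=\lf_1\oplus\lf_2$.

Identify $v\in\h$ with $(v,-v)\in\p$. Then $\V=\V_e$ is an ideal of $\lf_1\cap\lf_2$. With brackets taken in $\h$, (\ref{pm}) becomes
$$[U,X]-A_UX\in\lf_1\cap\lf_2^\perp,\qquad[U,X]+A_UX\in\lf_2\cap\lf_1^\perp.$$
Let $\mathcal M_1$ and $\mathcal M_2$ be the spans of these two families of vectors. Their orthogonal sum is the space $\mathcal M=[\V,\Hh]$ from the proof of Theorem \ref{trans}. Moreover, $[\mathcal M_1,\mathcal M_2]\subset\lf_1^\perp\cap\lf_2^\perp=0$.

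Each $v\in\V+\mathcal N$ normalizes $\V$ and hence preserves $\mathcal M$. It preserves each $\mathcal M_i$, since $\la[v,\mathcal M_1],\mathcal M_2\ra=\la v,[\mathcal M_1,\mathcal M_2]\ra=0$. So the subalgebra generated by $\mathcal M_i$ is an ideal of $\h$ contained in $\lf_i$, and it must be zero. Thus $A=0$ at $e$, and everywhere by Theorem \ref{trans}. Then $P$ is parallel, which contradicts irreducibility.
\end{proof}

\begin{pred}\label{simple}
Let $M$ be compact and not a sphere, with $\g$ simple, and let $0<\dim\F<\dim M$. Then $\F$ is congruent to a foliation from Example \ref{exT} or \ref{exQ}.
\end{pred}

\begin{proof}
We have $\g=\lf+\kk$, and $\lf\ne\g$ by irreducibility. The space $\V_x$ is a nonzero $(\lf\cap\kk)$-submodule of $\lf\cap\p$, and together with $\lf$ it determines $\F$. We select the symmetric subalgebras in Theorem \ref{Oni} and discard the spheres. Five cases remain.

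a) $M=\C P^{2n-1}$, $\lf=sp(n)$. An element of $\p$ at the point $\C e$ has image $\C e+\C v$, where $v\perp e$ is its value on $e$. If it commutes with the quaternionic structure $j$, then $v\in\C je$. So $\lf\cap\p$ lies in the tangent plane of the twistor fiber, which is an irreducible module.

b) $M=SO(2n)/U(n)$, $\lf=so(2n-1)$. At the point $j$, the elements of $\p$ anticommute with $j$. If such an element annihilates $e$, it annihilates $je$. So $\lf\cap\p$ is the tangent space of the twistor fiber, again an irreducible module.

c) $M=Q_n$, $su(2n-1)\subset\lf\subset su(2n-1)\oplus\R$. In the same way, an element of $\lf\cap\p$ acts by one scalar on $\C e+\C je$. So $\lf\cap\p\subset\R\Theta(x)\oplus T_xQ_{n-1}$. The two summands are irreducible and inequivalent under $sp(n-1)$. Hence $\F$ is $\G_1$, $\G_2$ or $\G_3$.

The last two cases do not occur. Indeed, $A\ne0$, so (\ref{pm}) gives a nonzero $K\in\lf^\perp$ with $\sigma K\in\lf$. Therefore the quadratic form $q(K)=-\trace(K\cdot\sigma K)$ must be degenerate on $\lf^\perp$. We compute it using the octonions $\mathbb O=\mathbb H\oplus\mathbb H^\perp$.

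d) $M$ is the Grassmannian of oriented planes in $\operatorname{Im}\mathbb O$, and $\lf=g_2$. Then $\lf^\perp$ consists of the cross products with vectors $v$. Let $x$ be the plane spanned by $i,j$. Write $v=v'+ck+v''$ with $v'\in x$ and $v''\perp\mathbb H$. Then $q=2|v'|^2+6c^2-2|v''|^2$.

e) After a triality automorphism, $M$ is the Grassmannian of oriented $3$-planes in $\mathbb O$, and $\lf=spin(7)$. Then $\lf^\perp$ consists of the left multiplications by $v\in\operatorname{Im}\mathbb O$. Let $x=\operatorname{Im}\mathbb H$, and write $v=v'+v''$ with $v'\in x$ and $v''\perp\mathbb H$. Then $q=4|v'|^2-4|v''|^2$.

Both forms are nondegenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The listed foliations are TGR-foliations: this is classical for the Hopf fibrations, and the others were treated in Section 1. Conversely, a TGR-foliation extends to $M$ by Proposition \ref{ext}.

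If $M$ is noncompact, then $R_\xi\le0$ and $A_\xi^2\le0$. Proposition \ref{key} gives $A=0$, which contradicts irreducibility.

If $M$ is a sphere, the leaves are great spheres. They are the level sets of a map of constant rank into a Grassmannian. So they are the fibers of a Riemannian submersion, and Theorem \ref{ER} applies.

The remaining spaces are covered by Propositions \ref{group} and \ref{simple}. Note that inversion is an isometry of a group which turns right cosets into left cosets.
\end{proof}

\section{Reducible spaces and Clifford-Killing spaces}

Now $M=M_0\times M_1\times\dots\times M_l$ is the de Rham decomposition of an arbitrary simply connected symmetric space, with Euclidean factor $M_0$. We say that two tangent vectors $v,w$ \emph{commute} if $R(v,w)=0$. Looking at each factor, one sees that this is equivalent to $R_wv=0$, and that the components of commuting vectors commute.

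The first lemma uses the splitting of Killing tensors on products; compare \cite{MNi}.

\begin{lemma}\label{split}
Let $M=M'\times M''$. Let $P',P''$ be the diagonal blocks of $P$, and let $T:TM''\to TM'$ be its off-diagonal block. Then $P'$ is a Killing tensor on $M'$ which does not depend on the point of $M''$. For each $v''\in TM''$, the field $Tv''$ on $M'$ is a Killing field of constant length.
\end{lemma}

\begin{proof}
Decompose $p(v)=\la Pv,v\ra$ as $p_{20}+p_{11}+p_{02}$ by the degrees in $v'$ and $v''$. The generators $\partial',\partial''$ of the geodesic flows of the factors commute, and each raises the corresponding degree by one. From $(\partial'+\partial'')p=0$ we get
$$\partial'p_{20}=0,\qquad\partial'p_{11}=-\partial''p_{20},\qquad\partial'p_{02}=-\partial''p_{11}.$$
Hence $(\partial')^3p=0$. Since $0\le p(v)\le|v|^2$, it follows that $\partial'p=\partial''p=0$, and the same holds for each of the three components. This proves everything except the constancy of length. For that, note that $P^2=P$ gives $|Tv''|^2=\la(P''-P''^2)v'',v''\ra$.
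\end{proof}

\begin{pred}\label{flat}
If the leaves of $\F$ are flat, they are the orbits of a CK-algebra.
\end{pred}

\begin{proof}
Vertical vectors commute, and $[A_U,A_W]=0$ by Lemma \ref{ab}. The curvature $R^D$ of the bundle $\V$ satisfies
$$\la R^D(v,w)U,W\ra=\la R(U,W)v,w\ra+\la[A_W,A_U]v,w\ra=0.$$
So $\V$ is spanned by global $D$-parallel sections. These have constant length and zero brackets. They are Killing fields, since $\nabla_vU=A_Uv$.
\end{proof}

\begin{pred}\label{irr}
Suppose that the leaves of $\F$ are locally irreducible and not flat. Then either they are the orbits of a CK-algebra, or $\F$ is the product of a foliation by points with one of the following: a TGR-foliation of a single factor $M_i$, or the octonionic foliation of two factors $S^7$.
\end{pred}

\begin{proof}
Let $P_{ij}:TM_j\to TM_i$ be the blocks of $P$. By Lemma \ref{split}, $P_{ij}$ depends only on $x_i$ and $x_j$. The projection $\V_x\to TM_i$ commutes with the operators $R(\V_x,\V_x)$, which act irreducibly on $\V_x$. So it multiplies all squared lengths by one number $c_i\ge0$, and $c_0=0$. Since $c_i$ depends only on $x_i$ and $\sum c_i=1$, all $c_i$ are constant.

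Let $I=\{i:c_i\ne0\}$. For $i\in I$, the Killing tensor $P_{ii}/c_i$ is the orthogonal projection onto the image of $\V$. By Lemma \ref{crit}, the projections of the leaves form a TGR-foliation $\F_i$ of $M_i$. If $I$ has one element, we are done.

Otherwise, apply Lemma \ref{split} with $M'=M_i$, $i\in I$. As $v''$ runs over one tangent space, the fields $Tv''$ form a Clifford-Killing space which spans the tangent bundle of $\F_i$. So the leaves have orthonormal Killing frames. By \cite[Theorem 11]{BN}, they are covered by a compact simple group or by $S^7$.

No nonzero Killing field is tangent to all fibers of $S^{15}\to S^8$. Indeed, an operator on $\mathbb O^2$ preserving all octonionic lines has the form $\diag(B,B)$, where $B$ commutes with all left multiplications, so $B$ is scalar. By Theorem \ref{main}, two cases remain.

\emph{Case 1: each $\F_i$ is a Hopf fibration with fiber $S^3$ or a coset foliation, possibly with one leaf.}
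Let $\cc_i$ be the span of the fields $Tv''$ for all $v''\in TM''$. We claim that $\cc_i$ lies in a CK-algebra $\hat\cc_i$.

In the Hopf case, an operator preserving every quaternionic line is a scalar multiplication, so $\cc_i\subset sp(1)$. On a simple group, the Killing field $(u,w)$ has constant length only if $\la\Ad(g)u,w\ra$ is constant, that is, only if $u=0$ or $w=0$. The map $v''\mapsto Tv''$ is analytic, so its whole image lies in one of these two subalgebras. This proves the claim.

Thus $\cc_i$ has a basis $K^i_a$ which is an orthonormal frame of $\F_i$. For $i\ne j$, the function $\la P_{ij}K^j_b,K^i_a\ra$ does not depend on $x_i$. By symmetry it does not depend on $x_j$, so it is constant. Hence $P$ maps $\bigoplus\cc_i$ into itself, and the image $\cc$ spans $\V$. A bracket of two fields of $\cc$ is vertical and lies in $\bigoplus\hat\cc_i$. It agrees with a field of $\cc$ at one point, and therefore everywhere. So $\cc$ is a CK-algebra.

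\emph{Case 2: for each $i\in I$, $M_i=S^7$ and $\F_i$ has one leaf.}
Along a leaf of $\F$ we then have $x_i=g_{ij}x_j$ with $g_{ij}\in O(8)$. Let $\Gamma_{ij}$ be the set of all $g_{ij}$ that occur. Fix $x_j$. The matrix $g_{ij}$ sends $x_j$ to $x_i$, and on $x_j^\perp$ it is a constant multiple of $P_{ij}$. By Lemma \ref{split} it depends linearly on $x_i$. So $\Gamma_{ij}$ is the unit sphere of an $8$-dimensional linear space of matrices, a Radon sphere in the terminology of \cite{BN}.

By Hurwitz's theorem, a bilinear map $\R^8\times\R^8\to\R^8$ which multiplies norms is the octonion product, up to orthogonal changes of coordinates. So if $I$ has two elements, we get the octonionic foliation.

Suppose that $I$ contains $1,2,3$. Choose coordinates in which one leaf satisfies $x_1=x_2=x_3$. Every pair $(g_{32},g_{21})$ occurs on some leaf, so $\Gamma_{32}\Gamma_{21}\subset\Gamma_{31}$. The three spheres contain the identity, so they coincide. Then they span an $8$-dimensional associative real division algebra, which does not exist.
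\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Products of the listed foliations are TGR-foliations. Conversely, let $\F$ be a TGR-foliation, extended to $M$. Let $\V=\V^0\oplus\dots\oplus\V^r$ be the local de Rham decomposition of the leaves, with flat part $\V^0$. It is parallel along the leaves and invariant under the flows of basic fields. It is defined globally, as $M$ is simply connected.

Let $U$ be a section of $\V^a$, let $X$ be basic, and let $W$ be vertical and orthogonal to $\V^a$. Then
$$\la\nabla_{X+W}U,X+W\ra=\la[X,U],W\ra=0.$$
So each $\V^a$ defines a TGR-foliation, to which Proposition \ref{flat} or \ref{irr} applies.

Consider first those $\V^a$ which are spanned by CK-algebras. Let $K,K'$ belong to two different ones. They are orthogonal Killing fields, so $\nabla_KK'=-\nabla_{K'}K$. The two sides lie in different summands of $\V$, so both vanish. Hence these algebras commute, and their sum is a CK-algebra $\cc$.

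By Theorem \ref{main} and Proposition \ref{irr}, each of the other $\V^a$ comes from a foliation of one or two factors of $M$. That foliation has a single leaf, or is $S^{15}\to S^8$, a twistor fibration, the octonionic foliation, or $\G_2$. Except for $\G_2$, no nonzero vector tangent to these factors commutes with all of $\V^a$. For $\G_2$, only the multiples of $\Theta$ do.

Different summands of $\V$ commute. So in every case except $\G_2$, the other summands have no component along these factors, and the foliation splits off as a direct factor. On a factor $Q_n$ carrying $\G_2$, the component of a field from $\cc$ is a Killing field of constant length proportional to $\Theta$, hence a constant multiple of $\Theta$. So what remains after the splitting is a foliation of Clifford-Killing type.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BN} V.N.~Berestovski\u\i, Yu.G.~Nikonorov, \emph{Clifford-Wolf homogeneous Riemannian manifolds}, J. Differential Geom. 82 (2009), 467--500.

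\bibitem{E1} R.H.~Escobales, \emph{Riemannian submersions with totally geodesic fibers}, J. Differential Geom. 10 (1975), 253--276.

\bibitem{E2} R.H.~Escobales, \emph{Riemannian submersions from complex projective space}, J. Differential Geom. 13 (1978), 93--107.

\bibitem{E3} R.H.~Escobales, \emph{Riemannian foliations of the rank one symmetric spaces}, Proc. Amer. Math. Soc. 95 (1985), 495--498.

\bibitem{GW} D.~Gromoll, G.~Walschap, \emph{Metric foliations and curvature}, Birkh\"auser, 2009.

\bibitem{Hel} S.~Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem{KS} M.~Kerin, K.~Shankar, \emph{Riemannian submersions from simple, compact Lie groups}, M\"unster J. Math. 5 (2012).

\bibitem{MNi} V.S.~Matveev, Yu.~Nikolayevsky, \emph{Killing tensors on reducible spaces}, Manuscripta Math.

\bibitem{MN} T.~Murphy, P.-A.~Nagy, \emph{Complex Riemannian foliations of open K\"ahler manifolds}, Trans. Amer. Math. Soc. 371 (2019).

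\bibitem{ON} B.~O'Neill, \emph{The fundamental equations of a submersion}, Michigan Math. J. 13 (1966), 459--469.

\bibitem{On} A.L.~Onishchik, \emph{Inclusion relations among transitive compact transformation groups}, Trudy Moskov. Mat. Obshch. 11 (1962), 199--242.

\bibitem{Oz} V.~Ozols, \emph{Clifford translations of symmetric spaces}, Proc. Amer. Math. Soc. 44 (1974), 169--175.

\bibitem{R1} A.~Ranjan, \emph{Riemannian submersions of spheres with totally geodesic fibres}, Osaka J. Math. 22 (1985), 243--260.

\bibitem{R2} A.~Ranjan, \emph{Riemannian submersions of compact simple Lie groups with connected totally geodesic fibres}, Math. Z. 191 (1986), 239--246.

\bibitem{Sp} L.D.~Speran\c{c}a, \emph{Totally geodesic Riemannian foliations on compact Lie groups}, arXiv:1703.09577.

\bibitem{Wolf} J.A.~Wolf, \emph{Locally symmetric homogeneous spaces}, Comment. Math. Helv. 37 (1962/63), 65--101.

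\end{thebibliography}

\end{document}
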